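\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jtau}{\langle \tau\rangle}
\begin{document}

\title[Failure of scattering for defocusing NLS on $\R^m\times\T$]{On the failure of scattering in the energy space for the defocusing nonlinear Schr\"odinger equation on waveguide $\R^m\times\T$ (when $m=2,3$)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two defocusing energy critical problems, the cubic Schr\"odinger equation on $\R^3\times\T$ and the quintic one on $\R^2\times\T$. Their $H^1$ solutions are known to scatter, and for the same equations on $\R^4$ and $\R^3$ finite energy alone implies scattering. We prove that on the two waveguides it does not: the data of forward global solutions which do not scatter are dense in the energy space. These solutions are asymptotic to a free wave plus a Gaussian of width $t^{1/2}$ which holds a prescribed amount of energy for all time. The proof rests on a self-similar system of lenses, a family of nonlinear beams which produces the lenses at a summable cost in energy, and a global estimate for the linearization around these beams.
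\end{abstract}

\maketitle

\section{Introduction}

The defocusing nonlinear Schr\"odinger equation on a waveguide reads
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=F(u)=|u|^{2k}u,\qquad (x,y)\in\R^m\times\T^n,\quad \T=\R/2\pi\mathbb Z .
\end{equation}
We are concerned with its two energy critical cases with $n=1$ and integer $k$. These are the cubic problem
\begin{equation}\label{cubic}
(i\partial_t+\Delta_{\R^3\times\T})u=|u|^2u
\end{equation}
and the quintic problem
\begin{equation}\label{quintic}
(i\partial_t+\Delta_{\R^2\times\T})u=|u|^4u .
\end{equation}
The energy $E(u)=\int\frac12|\nabla_{x,y}u|^2+\frac1{2k+2}|u|^{2k+2}$ is finite exactly on the \emph{energy space} $\cE$, whose norm is
\[
\|u\|_{\cE}=\|\nabla_{x,y}u\|_{L^2(\R^m\times\T)}+\|u\|_{L^{2k+2}(\R^m\times\T)} .
\]
We say that a solution \emph{scatters} if $e^{-it\Delta}\nabla_{x,y}u(t)$ converges in $L^2$ as $t\to+\infty$. Let us recall what is known.

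In \cite{CKSTT}, J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao proved that every finite energy solution of the defocusing quintic equation on $\R^3$ scatters. In \cite{RV}, E. Ryckman and M. Visan proved the same for the cubic equation on $\R^4$. Neither result assumes finite mass. The recent theorem of Q. Su and Z. Zhao \cite{SZ} on the focusing equation on $\R^3$ does not assume it either.

In \cite{HP}, Z. Hani and B. Pausader proposed that \eqref{nls} scatters when $\frac4m\le 2k\le\frac4{m+n-2}$, and they treated the quintic equation on $\R\times\T^2$ up to a conjecture on a resonant system. In \cite{TV2}, N. Tzvetkov and N. Visciglia settled the interior of this range for $n=1$. Mass critical endpoints are studied in \cite{CGYZ,CGZ,Z1}, and the focusing energy critical equation in \cite{Luo}.

In \cite{Z2}, Z. Zhao proved that all $H^1$ solutions of \eqref{cubic} and \eqref{quintic} are global and scatter. That paper is our starting point, and its results are used in Section 2.

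\textbf{A word on the mass:} The large data theorems on waveguides just listed all require $u_0\in L^2$, and the induction in \cite{Z2} runs on the sum of the mass and the energy. They leave open whether the full analogue of \cite{CKSTT,RV}, namely scattering for all data of finite energy, holds on a waveguide. We show that it fails, even for small energy, and that it fails arbitrarily close to every datum.

\textbf{A word on weakly localized states:} In the scattering theory of B. Liu and A. Soffer \cite{LS} (see the survey \cite{So}), a solution splits into a free wave and a part which may spread, but more slowly than a free wave. Examples with time dependent potentials are given in \cite{SW}, and examples for focusing equations in \cite{WLS}. In the one dimensional setting of \cite{SS} the spreading part carries no energy. The states found here occur for an autonomous defocusing equation with a pure power, and they can carry almost all of the energy.

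\textbf{The two problems side by side:} Functions independent of $y$ solve the cubic equation on $\R^3$ in one case and the quintic equation on $\R^2$ in the other. Both of these are $\dot H^{1/2}$ critical, and both become mass critical when one more variable is removed. The construction depends on these two facts, so one proof covers both problems.

Here are the main results. By a solution on $[0,\infty)$ we mean $u\in C([0,\infty);\cE\cap L^\infty)$ with $u-u(0)\in C([0,\infty);L^2)$ which satisfies the equation in distributions. It is determined by $u(0)$, by Gronwall's inequality for the $L^2$ norm of a difference.

\begin{theorem}\label{main1}
For each of the equations \eqref{cubic} and \eqref{quintic}, the initial data of solutions on $[0,\infty)$ which do not scatter form a dense subset of $\cE$. In particular there are such solutions with arbitrarily small energy.
\end{theorem}

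The second theorem describes these solutions. In Section 3 we define an explicit function $\Phi(t,x)$, $t\ge64$, $x\in\R^m$. Each $\Phi(t)$ is a complex Gaussian, and
\begin{equation}\label{selfsim}
\|\Phi(t)\|_{L^2(\R^m)}=1,\qquad |\Phi(4^mt,2^mx)|=2^{-m^2/2}|\Phi(t,x)| .
\end{equation}

\begin{theorem}\label{main2}
Consider \eqref{cubic} or \eqref{quintic}. Let $\phi$ be a Schwartz function on $\R^m\times\T$, let $g\in H^1(\T)$ have mean zero, and let $\frac12<\sigma\le1$ and $\epsilon>0$. There are a solution $u$ on $[0,\infty)$ and a function $u^+$ with $\nabla_{x,y}u^+\in L^2$ such that
\begin{equation}\label{close}
\|u(0)-\phi\|_{\cE}\le\|g'\|_{L^2(\T)}+\epsilon,\qquad \|u(0)-\phi\|_{\dot H^\sigma_xH^1_y}\le\epsilon,
\end{equation}
and
\begin{equation}\label{asym}
\lim_{t\to+\infty}\big\|\nabla_{x,y}\big(u(t)-e^{it\Delta}u^+-\Phi(t,x)\,e^{it\partial_y^2}g(y)\big)\big\|_{L^2(\R^m\times\T)}=0 .
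\end{equation}
If $g\neq0$, then $u$ does not scatter.
\end{theorem}

\emph{Remark 1.} The energy $\frac12\|g'\|_{L^2}^2$ stays at distance $O(t^{1/2})$ from the origin. For $\phi=0$ and $\epsilon$ small, this is as large a fraction of the total energy as we wish.

\emph{Remark 2.} The condition $\sigma>\frac12$ cannot be relaxed to $\sigma=\frac12$. Finite energy data which are small in $\dot H^{1/2}_xH^1_y$ scatter, by the Euclidean small data argument applied to $H^1_y$ valued functions as in \cite{TV1}. We do not use this fact.

\emph{Remark 3.} For $g\ne0$ our solutions have infinite mass, as they must by \cite{Z2}. The periodic variable is essential in the proof, and we do not decide whether finite energy solutions independent of $y$ always scatter.

The mechanism can be read from scaling. A wave $h(t,x)e^{i(y-t)}$ with $\|h\|_{L^2}=1$ has energy of order one however wide $h$ is. If $h$ has width $R\gg1$, its $\dot H^{1/2}$ norm is small and it evolves linearly. To keep its width near $t^{1/2}$ we need, at times $t\simeq R^2$, a confining potential of size $R^{-2}$ on the region $|x|\lesssim R$. We produce it as $(k+1)|w|^{2k}$, where $w$ is a beam independent of $y$, of width $R$ and length $KR$, which crosses this region with speed $K/R$. Up to logarithmic factors, the beam has mass $KR$ and energy $K^3/R$. If $R$ runs over the powers of $2$ and $K$ is a small power of $R$, the masses diverge and the energies are summable.

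There are two difficulties. First, the beams are large in the critical norm, so they have to be treated as nonlinear solutions. Second, the confinement must improve with $R$ for the losses to be summable, and then Gronwall's inequality for the linearized equation gives a bound that grows faster than any power of $t$. We replace it by a bound $t^{\kappa}$ with $\kappa$ small. The point is that a beam can only amplify waves which travel with it, and different beams have different velocities.

Several classical tools are used: Gaussian solutions for quadratic potentials, the pseudoconformal transform and the vector field $x+2it\nabla$ (see \cite{Caz}), the inequality of Brezis and Gallou\"et \cite{BG}, a normal form in the sense of Shatah \cite{Sh}, and integration backward from infinity as in Merle \cite{Me}. Confinement by a periodic sequence of lenses is a familiar idea in optics. Wave packets are also used as controls, for a different equation, by X. Chen, J. Holmer and S. Shen \cite{CHS}.

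\textbf{Plan of the paper:} Section 2 fixes the notation and derives a decay estimate from \cite{Z2}. Section 3 defines $\Phi$. Section 4 constructs the beams. Section 5 proves the global linear estimate. Section 6 builds an approximate solution, and Section 7 corrects it to an exact one and proves the two theorems.

\section{Notation and Preliminaries}

From now on $(m,k)=(3,1)$ or $(2,2)$, and $\beta=\frac1{2k}$. In both cases
\begin{equation}\label{exps}
(m-1)k=2,\qquad \frac m2-\frac1k=\frac12,\qquad \frac m4=\beta+\frac14,\qquad \beta\le\frac12 .
\end{equation}
The differential of $F$ is $F'(w)f=(k+1)|w|^{2k}f+k|w|^{2k-2}w^2\bar f$. We call the two functions multiplying $f$ and $\bar f$ its coefficients. The symbol $\nabla$ means $\nabla_x$, while $\Delta$ is the full Laplacian. The coordinates $x_j$ and the basis vectors $\be_j$ of $\R^m$ are indexed by $j$ modulo $m$. In any dimension, $\eta$ is a smooth function with $0\le\eta\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

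\textbf{Function spaces.} We view functions on $\R^m\times\T$ as functions of $x$ with values in the algebra $H^1(\T)$, and write
\[
\|f\|_p=\|f\|_{L^p_xH^1_y},\qquad \cH^a=H^a_xH^1_y,\qquad \cW^a=W^{a,\infty}_xH^1_y .
\]
For functions independent of $y$ these are the usual norms, up to a constant. The space $\cH^a$ is an algebra for $a>\frac32$. The following interpolation inequalities hold for Hilbert space valued functions, with any $0<\delta<1$:
\begin{equation}\label{GN}
\|f\|_\infty\lesssim\|f\|_2^{1-\frac m4}\|\nabla^2f\|_2^{\frac m4},\qquad
\|f\|_\infty\lesssim_\delta\|f\|_{\cH^2}^{\delta}\|\nabla f\|_{\cH^1}^{1-\delta},\qquad
\|\nabla f\|_4^2\lesssim\|f\|_\infty\|\nabla^2f\|_2 .
\end{equation}

\textbf{Parameters.} We fix $\kappa>0$, smaller than $\frac14(\sigma-\frac12)$ and than a small absolute constant. For $j\ge3$ put
\[
R_j=2^j,\qquad K_j=2^{\kappa j},\qquad v_j=K_j/R_j,\qquad \lambda_j=2K_j^{1/2}/R_j,\qquad B_j=\log j .
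\]
The beams are indexed by $j\ge j_0$, where $j_0$ is large. Implicit constants may depend on $\kappa$, $\phi$, $g$ and on the number of derivatives involved, but never on $j$ or $j_0$. We write $X\lessapprox X'$ if $X\le C_\delta2^{\delta j}X'$ for every $\delta>0$. Thus $\exp(CB_j^C)\lessapprox1$. We write $t^{a+}$ for $t^{a+C\kappa}$ with $C$ an absolute constant.

We need the following facts from \cite[Theorems 1.1 and 1.2, Lemmas 4.2 and 4.7]{Z2}. They involve a solution space $X^1(I)\subset L^\infty(I;H^1(\R^m\times\T))$, which contains the free waves, and a weaker spacetime norm $Z(I)$. If $u\in X^1(\R)$, then $\R$ splits into finitely many intervals on which $\|u\|_Z$ is as small as we wish. Put $\|u\|_{Z'}=\|u\|_Z^{3/4}\|u\|_{X^1}^{1/4}$.

\begin{theorem}[\cite{Z2}]\label{zhao}
Every datum in $H^1(\R^m\times\T)$ gives rise to a solution in $X^1(\R)\cap C(\R;H^1)$ which scatters in $H^1$. Moreover, if $I$ has left endpoint $t_0$ and each $\tilde u_l$ is $u_l$ or $\bar u_l$, then
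\[
\Big\|\int_{t_0}^te^{i(t-t')\Delta}\prod_{l=1}^{2k+1}\tilde u_l\,dt'\Big\|_{X^1(I)}\lesssim\sum_{l}\|u_l\|_{X^1(I)}\prod_{l'\ne l}\|u_{l'}\|_{Z'(I)} .
\]
\end{theorem}

\begin{lemma}[Decay]\label{decay}
The solution $u_*$ with Schwartz datum $\phi$ satisfies, for $t\ge0$,
\[
\|u_*(t)\|_{\cH^2}\lesssim1,\qquad \|u_*(t)\|_{\cW^2}\lesssim\jt^{-m/2}=\jt^{-2\beta-\frac12}.
\]
\end{lemma}

\emph{Proof:} Split $[0,\infty)$ into finitely many intervals $I$ on which $\|u_*\|_{Z'(I)}$ is small. On each of them the map $u\mapsto u+i\int_{t_0}^te^{i(t-t')\Delta}F(u)\,dt'$ is a continuous polynomial on $X^1(I)$, and its differential at $u_*$ is close to the identity. By the inverse function theorem, the solution map is $C^\infty$ from a neighborhood of $\phi$ in $H^1$ to $L^\infty([0,\infty);H^1)$. The data $e^{ix\cdot\xi}\phi(x-x_*,y)$ depend smoothly on $(\xi,x_*)$ in $H^1$, and their solutions are the Galilean transforms of translates of $u_*$. Differentiating at $(0,0)$, we find that $(x+2it\nabla)^\alpha\partial_x^\gamma u_*$ is bounded in $H^1$ for all $\alpha,\gamma$. For $t\ge1$, apply the first inequality of \eqref{GN} to $e^{-i|x|^2/4t}\partial_x^\gamma u_*$. For $t\le1$, apply it to $\partial_x^\gamma u_*$. \qed

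\section{The Gaussian profile}

For a smooth function $\ell(t)>0$, a direct computation shows that
\[
\varphi_\ell(t,x)=\pi^{-1/4}\ell^{-1/2}\exp\Big(-\frac{x^2}{2\ell^2}+i\frac{\dot\ell}{4\ell}x^2-i\int_1^t\ell^{-2}\Big),\qquad x\in\R,
\]
has $L^2$ norm one and solves
\[
(i\partial_t+\partial_x^2)\varphi_\ell=\omega_\ell(t)\,x^2\varphi_\ell,\qquad \omega_\ell=\ell^{-4}-\frac{\ddot\ell}{4\ell}.
\]
For $\ell=(1+4t^2)^{1/2}$ we have $\omega_\ell=0$. Fix a smooth positive $\ell$ on $(0,\infty)$ such that
\[
\ell(4^mt)=2^m\ell(t)\quad\text{for all }t,\qquad \ell(t)=(1+4t^2)^{1/2}\quad\text{for }\tfrac53\le t\le\tfrac43\cdot4^m .
\]
This only requires a smooth positive interpolation on $[\frac43,\frac53]$. Then $q=\omega_\ell1_{[4/3,5/3]}$ is smooth. For $l=0,\dots,m-1$ let $\ell_l(t)=2^l\ell(4^{-l}t)$. By scaling,
\[
\omega_{\ell_l}(t)=\sum_{j\equiv l\ (\mathrm{mod}\ m)}16^{-j}q(4^{-j}t).
\]

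The potentials must be nonnegative where they matter, so we add a function of time. Fix $\chi\in C_c^\infty((1,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac43,\frac53]$, and let $C_0=1+4\sup|q|$. The $j$-th \emph{lens} is
\[
V_j^*(t,x)=R_j^{-2}\mathcal V_j(t/R_j^2,x/R_j),\qquad \mathcal V_j(\tau,x)=\chi(\tau)^{2k}\big(C_0B_j^2+q(\tau)x_j^2\big).
\]
It acts during the time interval $[R_j^2,2R_j^2]$ and depends on the single coordinate $x_j$. For $t\ge64$ we define
\[
\Phi(t,x)=\exp\Big(-i\int_{64}^t\sum_{j\ge3}V_j^*(t',0)\,dt'\Big)\prod_{l=0}^{m-1}\varphi_{\ell_l}(t,x_l).
\]
Then \eqref{selfsim} holds. Since $\ell_l\simeq t^{1/2}$ and $|\dot\ell_l|\lesssim t^{-1/2}$, we also have
\begin{equation}\label{Phi}
(i\partial_t+\Delta)\Phi=\sum_{j\ge3}V_j^*\Phi,\qquad |\Phi(t,x)|\lesssim t^{-m/4}e^{-c|x|^2/t},\qquad \|\nabla^a\Phi(t)\|_2\lesssim t^{-a/2}.
\end{equation}

\section{Nonlinear Analysis of the Beams}

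All functions in this section are independent of $y$. We first construct the beam which produces the $j$-th lens. We drop the index $j$ and use the variables rescaled by $R$, with time $\tau=t/R^2$. Write $x=(z,x')$, where $z=x_{j+1}$ is the direction of motion. Note that $x'\in\R^{m-1}$ contains the coordinate $x_j$.

\textbf{The slices.} Let
\[
A(s,x')=(k+1)^{-\beta}\chi(s)\,\eta(x'/B)\,\big(C_0B^2+q(s)x_j^2\big)^{\beta}.
\]
On the support of $A$ the last bracket is comparable to $B^2$. So $A$ is smooth, its derivatives are $O(B)$, and
\begin{equation}\label{Apot}
(k+1)A(\tau,x')^{2k}=\eta(x'/B)^{2k}\,\mathcal V_j(\tau,x).
\end{equation}
The slice of the beam which passes $z=0$ at time $s$ should have the profile $A(s,\cdot)$ at that moment. We therefore define $U(\tau,s,x')$ by
\begin{equation}\label{Ueq}
(i\partial_\tau+\Delta_{x'})U=F(U),\qquad U(s,s,x')=A(s,x').
\end{equation}
It vanishes unless $1<s<2$.

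Let $\Gamma$ stand for any of $\partial_s$, the components of $\nabla_{x'}$, and the components of $J=x'+2i\tau\nabla_{x'}$. Let $\|f\|_{Z^N}$ be the sum of the norms $\|\Gamma^\alpha f\|_{L^2_{s,x'}}$ over all words of length at most $N$. Each $\Gamma$ commutes with $i\partial_\tau+\Delta_{x'}+c\,\partial_s^2$ for $c\in\R$, and obeys the Leibniz rule, up to signs, on products $f_1\bar f_2f_3\cdots f_{2k+1}$. Sobolev embedding for $f$ and for $e^{-i|x'|^2/4\tau}f$, together with $\frac{m-1}2=\frac1k$, gives
\begin{equation}\label{KS}
\|f\|_{L^\infty}\lesssim\jtau^{-1/k}\|f\|_{Z^2},\qquad
\|f_1\bar f_2\cdots f_{2k+1}\|_{Z^N}\lesssim\jtau^{-2}\prod_l\|f_l\|_{Z^N}\quad(N\ge4).
\end{equation}

\begin{lemma}\label{slices}
For $\tau\ge0$ and every $N$,
\begin{equation}\label{Ubounds}
\|U(\tau)\|_{L^\infty}^{2k}\le CB^C\jtau^{-2},\qquad \|U(\tau)\|_{Z^N}\lessapprox1 .
\end{equation}
If $(i\partial_\tau+\Delta_{x'}+c\,\partial_s^2)f=F'(U)f+G$ on an interval $I\subset[0,\infty)$ containing $\tau_0$, then, uniformly in $c$,
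\begin{equation}\label{Ulin}
\sup_I\|f\|_{Z^N}\lessapprox\|f(\tau_0)\|_{Z^N}+\int_I\|G\|_{Z^N}\,d\tau .
\end{equation}
\end{lemma}

\emph{Proof:} Fix $s\in[1,2]$. Equation \eqref{Ueq} is the defocusing mass critical equation in dimension $m-1\le2$, so its Schwartz solutions are global \cite{Caz}. By conservation of mass and energy, $\|U(\tau)\|_{H^1_{x'}}\le CB^C$. It follows that $\int\|U\|_{L^\infty_{x'}}^{2k}d\tau\le1$ on intervals of length $cB^{-C}$. For the quintic problem this is the embedding $H^1(\R)\subset L^\infty$. For the cubic problem it follows from the $L^4_\tau W^{1,4}(\R^2)$ bound of the subcritical local theory. So the integral over $|\tau-s|\le2$ is at most $CB^C$.

The pseudoconformal transform
\[
\widetilde U(\tau',\xi)=(\tau')^{-1/k}e^{i|\xi|^2/4\tau'}\,\overline{U(s+1/\tau',s,\xi/\tau')},\qquad 0<\tau'\le1,
\]
solves the same equation. Its $H^1$ norm at $\tau'=1$ is at most $CB^C$, because $\frac d{d\tau}\|x'U\|_{L^2}\le2\|\nabla_{x'}U\|_{L^2}$. The preceding argument applies to it, and the transform preserves $\int\|U\|^{2k}_{L^\infty}d\tau$. Hence
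\[
\int_0^\infty\|U\|_{L^\infty_{x'}}^{2k}\,d\tau\le CB^C .
\]
We have $\|\nabla_{x'}^NF(U)\|_{L^2}\lesssim\|U\|_{L^\infty}^{2k}\|\nabla_{x'}^NU\|_{L^2}$, and the same with $J$ in place of $\nabla_{x'}$, by gauge invariance. Gronwall's inequality bounds $\nabla_{x'}^NU$ and $J^NU$ in $L^2_{x'}$ by $\exp(CB^C)$. Mixed words in $\nabla_{x'}$ and $J$ obey the same bound, as one sees by conjugating with $e^{i\tau\Delta_{x'}}$. Now apply the inequality \cite{BG}
\[
\|f\|_{L^\infty}\lesssim(1+\|f\|_{H^1})\log^{1/2}(2+\|f\|_{H^2})
\]
to $U$ and to $\widetilde U$. This proves the first bound in \eqref{Ubounds}.

Next, apply a word $\Gamma^\alpha$ to the equation for $f$. The terms in which all of $\Gamma^\alpha$ falls on $f$ are $O(|U|^{2k}|\Gamma^\alpha f|)$, and they contribute a Gronwall factor $\exp(CB^C)\lessapprox1$. The other terms contain a shorter word applied to $f$. Their coefficients are $\lessapprox\jtau^{-2}$ in $L^\infty$, provided the words applied to $U$ are already under control. Induction on the length of the word therefore gives \eqref{Ulin}, at this stage for fixed $s$, for $c=0$ and for words without $\partial_s$.

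We use this to bound $\partial_s^nU$ by induction on $n$. It solves the linearized equation with a source that is a sum of products of lower $s$-derivatives of $U$, and these products decay like $\jtau^{-2}$. Its value at $\tau=s$ is a polynomial in $A$ and its derivatives: differentiate the initial condition in \eqref{Ueq} and eliminate $\partial_\tau$ by the equation. This proves the second bound in \eqref{Ubounds}. The argument of the previous paragraph now gives \eqref{Ulin} in general. \qed

\textbf{The exact beam.} Fix an integer $N\ge20/\kappa$. Let $W$ be the solution of
\[
(i\partial_\tau+\Delta_{x'}+(2K)^{-2}\partial_s^2)W=F(W),\qquad W(0)=U(0).
\]
Then $Y(\tau,\zeta,x')=W(\tau,-\zeta/2K,x')$ is a global Schwartz solution of $(i\partial_\tau+\Delta)Y=F(Y)$ on $\R^m$.

\begin{lemma}\label{exact}
If $j$ is large, then $\|W(\tau)\|_{Z^N}\lessapprox1$ for all $\tau\ge0$, and
\[
\sup_{0\le\tau\le K}\|W-U\|_{Z^N}\lessapprox K^{-1},\qquad \int_0^\infty\|W\|_{L^\infty}^{2k}\,d\tau\le CB^C .
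\]
\end{lemma}

\emph{Proof:} The difference $f=W-U$ solves the equation of Lemma \ref{slices} with $f(0)=0$ and
\[
G=-(2K)^{-2}\partial_s^2U+F(U+f)-F(U)-F'(U)f .
\]
By \eqref{KS} and \eqref{Ulin}, on $[0,\tau]\subset[0,K]$ we have $\sup\|f\|_{Z^N}\lessapprox K^{-1}+\sup\|f\|_{Z^N}^2$, as long as $\|f\|_{Z^N}\le1$. A continuity argument gives the bound for $W-U$. For $\tau\ge K$, \eqref{KS} gives $\frac d{d\tau}\|W\|_{Z^N}\lesssim\tau^{-2}\|W\|_{Z^N}^{2k+1}$. Since $\|W(K)\|_{Z^N}^{2k}\ll K$, the norm at most doubles. The integral bound follows from these two facts, \eqref{KS} and \eqref{Ubounds}. \qed

Let $P=\eta(D/K^{1/2})$, a Fourier multiplier on $\R^m$, and let $\xi_j=v_j\be_{j+1}$. Returning to the original variables, we define the $j$-th beam by
\[
\tilde w_j(t,x)=R_j^{-1/k}(PY)(t/R_j^2,x/R_j),\qquad w_j(t,x)=e^{i(x\cdot\xi_j-t|\xi_j|^2)}\,\tilde w_j(t,x-2t\xi_j).
\]
We also put
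\[
V_j=(k+1)|w_j|^{2k},\qquad Q_j=k|w_j|^{2k-2}w_j^2,\qquad b_j(t)=R_j^{-2}\|W(t/R_j^2)\|_{L^\infty}^{2k},
\]
\[
S_j(t)=\{2(t-t')\xi_j:R_j^2\le t'\le2R_j^2\},\qquad
\Omega_j(t)=\{x:\operatorname{dist}(x,S_j(t))\le K_j^{3/4}(R_j+t/R_j)\}.
\]

\begin{theorem}\label{beam}
For $j$ large and $t\ge0$ the following hold.

(1) The Fourier transform of $w_j(t)$ is supported in $|\xi-\xi_j|\le\lambda_j$. Moreover $\|w_j(t)\|_2\lessapprox(K_jR_j)^{1/2}$, and $e^{-it\Delta}w_j(t)$ converges in $L^2$ as $t\to\infty$.

(2) We have $\|w_j\|_\infty\lesssim b_j^\beta$ and $\|\partial_t\tilde w_j\|_\infty\lesssim\lambda_j^2b_j^\beta$, where
\[
b_j(t)\lessapprox\frac{R_j^2}{(R_j^2+t)^2},\qquad \int_0^\infty b_j\,dt\le CB_j^C .
\]

(3) $\|w_j(t)\|_{L^2(\Omega_j(t)^c)}\lesssim R_j^{-1}(R_j^2+t)^{-1}$ and $\|(i\partial_t+\Delta)w_j-F(w_j)\|_2\lesssim R_j^{-1}(R_j^2+t)^{-2}$.

(4) $\int_{64}^\infty\|(V_j-V_j^*)\Phi\|_2\,dt\lesssim j^{-2}$.
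\end{theorem}

\emph{Proof:} By \eqref{exps}, the rescaling multiplies $L^2$ norms by $R^{1/2}$. Lemma \ref{exact} and \eqref{KS} give
\begin{equation}\label{Ybounds}
\|Y\|_{H^N}\lessapprox K^{1/2},\qquad \|Y\|_{L^\infty}^{2k}\lessapprox\jtau^{-2},\qquad \|F(Y)\|_{H^N}\lessapprox K^{1/2}\jtau^{-2}.
\end{equation}
Parts (1) and (2) follow. For the time derivative we use $\partial_\tau PY=i\Delta PY-iPF(Y)$ and $\|Y\|_{L^\infty}^{2k}\le K$.

For the second bound in (3), the rescaled error is $(P-1)F(Y)+F(Y)-F(PY)$. Its $L^2$ norm is $\lessapprox K^{(1-N)/2}\jtau^{-2}$, hence $\lesssim R^{-4}\jtau^{-2}$, which suffices.

For the first bound, let $S=[-4K,-2K]\times\{0\}$ and $d=1+\operatorname{dist}(\cdot,S)$. Local conservation of mass, followed by interpolation on unit cubes and H\"older's inequality, gives
\[
\frac d{d\tau}\|d^NY\|_{L^2}\lesssim\|d^{N-1}\nabla Y\|_{L^2}\lesssim\|d^NY\|_{L^2}^{1-1/N}\|Y\|_{H^N}^{1/N}.
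\]
On the support of $Y(0)$ we have $d=1+|x'|$. Therefore $\|d^NY(\tau)\|_{L^2}\lessapprox K^{1/2}\jtau^N$. Fix $\tau$ and let $D_*=K^{3/4}(1+\tau)$. For $0\le\tau'\le\tau$, nonstationary phase shows that the kernel of $e^{i(\tau-\tau')\Delta}P$ has $L^1$ norm $O(D_*^{-N})$ on $|x|\ge D_*/2$. In Duhamel's formula for $PY$, split $Y(0)$ and $F(Y)$ according to whether the distance to $S$ exceeds $D_*/2$. Use the kernel bound for the near part and the weighted bound for the far part. We get
\[
\|PY(\tau)\|_{L^2(\operatorname{dist}(\cdot,S)\ge D_*)}\lessapprox K^{1/2}D_*^{-N}\Big(1+\int_0^\tau\langle\tau'\rangle^{N-2}d\tau'\Big)\lesssim K^{\frac12-\frac{3N}4}\jtau^{-1}.
\]
This is $\lesssim R^{-4}\jtau^{-1}$, and (3) follows by rescaling.

The integral in (4) is scale invariant, and so is the Gaussian bound in \eqref{Phi}. We compute in the rescaled variables. The times $\tau\ge K^{1/2}$ contribute $\lessapprox K^{-1/2}$, by \eqref{Ybounds}. For $\tau\le K^{1/2}$ we use $\|(1-P)Y\|_{L^\infty}+\|W-U\|_{L^\infty}\lessapprox K^{-1}$ and $\|\partial_sU\|_{L^\infty}\lessapprox1$. The point $\zeta=z-2K\tau$ corresponds to $s=\tau-z/2K$, and $U(\tau,\tau,x')=A(\tau,x')$. Hence
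\[
|PY(\tau,z-2K\tau,x')-A(\tau,x')|\lessapprox K^{-1}(1+|z|).
\]
Replacing $PY$ by $A$ thus costs $\lessapprox K^{-1}\int_0^{K^{1/2}}(1+\tau^{1/2})\,d\tau\lesssim K^{-1/4}$. Finally, by \eqref{Apot}, the function $(k+1)A^{2k}-\mathcal V_j$ is $O(|x'|^2)$ and is supported in $\{1\le\tau\le2,\ |x'|\ge B\}$. It contributes $O(e^{-cB^2})=O(j^{-2})$. \qed

\textbf{The sum of the beams.} The beams never meet.

\begin{lemma}\label{disjoint}
If $j_0$ is large, the sets $\Omega_j(t)$, $j\ge j_0$, are pairwise disjoint for every $t\ge0$.
\end{lemma}

\emph{Proof:} Let $l<j$ and $M=v_lt+K_jR_j$. The radii in the definitions of $\Omega_l$ and $\Omega_j$ are at most $K_l^{-1/4}M$. So it is enough to show that $|p-p'|\gtrsim M$ for $p\in S_l(t)$ and $p'\in S_j(t)$.

If the two segments lie on the same axis, then $j\ge l+2$, and
\[
|p-p'|\ge2\big((v_l-v_j)t+K_jR_j-2K_lR_l\big)\ge M .
\]
Otherwise $|p-p'|\ge\max(|p|,|p'|)$. We have $|p'|\ge\frac12K_jR_j$ for $t\le\frac34R_j^2$, and $|p|\ge\frac23v_lt$ for $t\ge3R_l^2$. This settles the case $3R_l^2\le t\le\frac34R_j^2$. For smaller $t$ the first bound applies and $M\lesssim K_jR_j$. For larger $t$ the second applies and $M\lesssim v_lt$. \qed

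Summing over $j\ge j_0$, define
\[
w=\sum w_j,\qquad V=\sum V_j,\qquad Q=\sum Q_j,\qquad Lf=Vf+Q\bar f,\qquad e=(i\partial_t+\Delta)w-F(w).
\]

\begin{lemma}\label{sum}
For $t\ge0$,
\begin{gather}
\|w\|_\infty\lesssim\jt^{-\beta+},\qquad \|\nabla w\|_{\cW^1}\lesssim\jt^{-2\beta+},\label{w}\\
\|\nabla^aV\|_\infty+\|\nabla^aQ\|_\infty\lesssim\jt^{-1-\frac12\min(a,2)+},\qquad \|\partial_tQ\|_{\cW^2}\lesssim\jt^{-2+},\label{VQ}\\
\|V\|_{\cH^2}+\|Q\|_{\cH^2}\lesssim\jt^{\beta-\frac34+},\qquad \|e\|_{\cH^2}\lesssim\jt^{-2+},\label{err}
\end{gather}
and the coefficients of $F'(w)-L$ are $O(\jt^{\beta-2+})$ in $\cH^2$. All these quantities tend to $0$ as $j_0\to\infty$, uniformly in $t$, and so does $\|w\|_{\cE}+\|w\|_{\dot H^\sigma}$.
\end{lemma}

\emph{Proof:} The functions $w_j,V_j,Q_j$ have frequencies $O(v_j)$, and $\|\partial_tQ_j\|_\infty\lesssim v_j^2b_j$. By Bernstein's inequality, \eqref{w}, \eqref{VQ} and the first bound in \eqref{err} follow from the geometric sums
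\[
\sum b_j^\beta\lesssim\jt^{-\beta+},\qquad \sum v_jb_j^\beta\lesssim\jt^{-2\beta+},\qquad
\sum b_j^{1-\beta}\|w_j\|_2\lesssim\jt^{\beta-\frac34+},
\]
\[
\sum v_j^ab_j\lesssim\jt^{-1-\frac a2+}\qquad(a=0,1,2).
\]
Let $\mathcal P$ be a monomial of degree $n\ge2$ in $(w,\bar w)$. By Lemma \ref{disjoint}, $\mathcal P(\sum1_{\Omega_j}w_j)=\sum\mathcal P(1_{\Omega_j}w_j)$. Hence Theorem \ref{beam}(3) gives
\[
\Big\|\mathcal P(w)-\sum\mathcal P(w_j)\Big\|_2\lesssim\Big(\sum b_j^\beta\Big)^{n-1}\sum\|w_j\|_{L^2(\Omega_j^c)}\lesssim\jt^{-(n-1)\beta-1+}.
\]
We take $n=2k+1$ for $e$, adding the errors of Theorem \ref{beam}(3), and $n=2k$ for $F'(w)-L$. All these functions have bounded frequencies, so their $\cH^2$ and $L^2$ norms are comparable. The series above converge uniformly in $t$, which gives the statement about $j_0\to\infty$. Lastly,
\begin{equation}\label{wenergy}
\|w_j\|_{\dot H^\sigma}+\|\nabla w_j\|_2\lessapprox v_j^\sigma(K_jR_j)^{1/2}\le R_j^{\frac12-\sigma+2\kappa},\qquad
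\|w_j\|_{L^{2k+2}}^{2k+2}\lessapprox K_j/R_j ,
\end{equation}
and both bounds decay geometrically. \qed

\section{Global linear estimate}

\begin{theorem}\label{linear}
Let $1\le t\le T$ and let $r\in C([t,T];\cH^0)$ solve $(i\partial_t+\Delta)r=Lr+G$. Then
\[
\|r(t)\|_2\lesssim T^\kappa\|r(T)\|_2+\int_t^T(t')^\kappa\|G(t')\|_2\,dt' .
\]
\end{theorem}

\emph{Proof:} By Duhamel's formula we may take $G=0$. Since $L$ commutes with $\partial_y$, we may work with the norm $\|\cdot\|$ of $L^2(\R^m\times\T)$. Let $\theta=\kappa/100$ and $b=\sum b_j$. By Theorem \ref{beam}(2), $b(t)\lesssim_\delta t^{-1+\delta}$ for every $\delta>0$. We will show that, for $T$ larger than some $T_*$ independent of $j_0$,
\begin{equation}\label{block}
\mu:=\sup_I\|r\|\le T^{\kappa\theta}\|r(T)\|,\qquad I=[T^{1-\theta},T].
\end{equation}
Iterating along the times $T^{(1-\theta)^l}$, $l=0,1,\dots$, gives a factor at most $T^\kappa$. Gronwall's inequality handles $[1,T_*]$. So \eqref{block} implies the theorem.

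Call a term \emph{negligible} if its norm in $L^1(I;L^2)$ is $O(T^{-\theta/2}\mu)$. Any term of size $O(T^{-\kappa/5}b\,\|r\|)$ in $L^2$ is negligible.

\emph{The active beams.} Write $T=4^n$ with $n$ real, and let $\cA=\{j\ge j_0:|j-n|\le2\theta n\}$. By Theorem \ref{beam}(2), $\int_Ib_j\lessapprox\min(T4^{-j},4^jT^{\theta-1})$. So the part of $Lr$ coming from $j\notin\cA$ is negligible. For $j\in\cA$,
\[
v_j\ge v:=2^{-(1-\kappa)(1+2\theta)n},\qquad \lambda_j\le\lambda:=2\cdot2^{-(1-\kappa/2)(1-2\theta)n},
\]
and on $I$ we have
\begin{equation}\label{gain}
\lambda/v+b/v^2\lesssim T^{-\kappa/5}.
\end{equation}
The points $\xi_j$, $j\in\cA$, are at mutual distance at least $v/2$, because $v_j/v_{j+1}=2^{1-\kappa}$. Put
\[
\Pi_j=\eta\big(20(D_x-\xi_j)/v\big),\qquad \Pi_j'=\eta\big(8(D_x-\xi_j)/v\big),\qquad V_\cA=\sum_{j\in\cA}V_j .
\]

\emph{For the nonresonant part:} We remove the terms $Q_j\overline{(1-\Pi_j)r}$. Let
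\[
\psi_j=\tfrac12\big(|D_x-\xi_j|^2-\partial_y^2\big)^{-1}(1-\Pi_j)r .
\]
Then
\[
\|\psi_j\|\lesssim v^{-2}\|r\|,\qquad \|(\nabla-i\xi_j)\psi_j\|\lesssim v^{-1}\|r\|,\qquad \|(i\partial_t+\Delta)\psi_j\|\lesssim v^{-2}b\,\|r\| .
\]
Apply the Galilean transformation which takes $w_j$ to $\tilde w_j$. It takes $\psi_j$ to a function $\psi$, and $Q_j\bar\psi_j$ to $\widetilde Q\bar\psi$, where $\widetilde Q=k|\tilde w_j|^{2k-2}\tilde w_j^2$. We have the identity
\[
(i\partial_t+\Delta)(\widetilde Q\bar\psi)=2\widetilde Q\,\Delta\bar\psi-\widetilde Q\,\overline{(i\partial_t+\Delta)\psi}+2\nabla\widetilde Q\cdot\nabla\bar\psi+\bar\psi\,(i\partial_t+\Delta)\widetilde Q .
\]
The first term on the right is the transform of $-Q_j\overline{(1-\Pi_j)r}$. By Theorem \ref{beam}, $|\nabla\widetilde Q|\lesssim\lambda b_j$ and $|(i\partial_t+\Delta)\widetilde Q|\lesssim\lambda^2b_j$. So by \eqref{gain} the other three terms are $O(T^{-\kappa/5}b_j\|r\|)$ in $L^2$. Set
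\[
r^\sharp=r+\sum_{j\in\cA}Q_j\bar\psi_j .
\]
Then $\|r^\sharp-r\|\lesssim T^{-\kappa/5}\|r\|$, and
\begin{equation}\label{sharp}
(i\partial_t+\Delta)r^\sharp=V_\cA r^\sharp+\sum_{j\in\cA}Q_j\overline{\Pi_jr^\sharp}+\text{negligible}.
\end{equation}

\emph{For the resonant part:} The Fourier transform of $Q_j$ is supported in $|\xi-2\xi_j|\le2k\lambda$. So that of $Q_j\overline{\Pi_jr^\sharp}$ is supported in $|\xi-\xi_j|\le v/10+2k\lambda\le v/8$. It follows that $\Pi_j'$ preserves the $j$-th term of the sum in \eqref{sharp} and annihilates the others. Since $V_\cA$ has frequencies $O(\lambda)$,
\[
\|[\Pi_j',V_\cA]\|_{L^2\to L^2}\lesssim v^{-1}\|\nabla V_\cA\|_{L^\infty}\lesssim b\lambda/v .
\]
Therefore $r_j=\Pi_j'r^\sharp$ satisfies
\[
(i\partial_t+\Delta)r_j=V_\cA r_j+Q_j\overline{\Pi_jr_j}+\text{negligible}.
\]
The potential $V_\cA$ is real, so only the $j$-th beam enters Gronwall's inequality:
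\[
\sup_I\|r_j\|\lesssim\exp(CB_j^C)\big(\|r(T)\|+T^{-\theta/2}\mu\big).
\]
We insert this into the $L^2$ estimate for \eqref{sharp}, using $\Pi_jr^\sharp=\Pi_jr_j$. Since $j\lesssim\log T$ on $\cA$, for every $\delta>0$ we obtain
\[
\mu\lesssim\|r(T)\|+T^{-\theta/2}\mu+\sum_{j\in\cA}B_j^C\sup_I\|r_j\|\lesssim_\delta T^\delta\big(\|r(T)\|+T^{-\theta/2}\mu\big).
\]
With $\delta=\kappa\theta/2$ and $T$ large, this gives \eqref{block}. \qed

\section{Approximate solution}

The potential created by the beams confines a linear wave.

\begin{lemma}\label{trapped}
There is a solution $h(t,x)$ of $(i\partial_t+\Delta)h=Vh$ on $[0,\infty)\times\R^m$ with $\|h\|_{L^2(\R^m)}=1$,
\[
\lim_{t\to\infty}\|h(t)-\Phi(t)\|_2=0,\qquad \|\nabla^ah(t)\|_2\lesssim\jt^{-\frac12\min(a,2)+}\quad(1\le a\le5).
\]
As $j_0\to\infty$, $\|\nabla h(t)\|_{\cH^4}\to0$ uniformly in $t$.
\end{lemma}

\emph{Proof:} Let $h_T$ be the solution with $h_T(T)=\Phi(T)$. The flow is unitary, and the lenses with $j<j_0$ vanish for $t\ge4^{j_0}$. So, for $4^{j_0}\le t\le T$,
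\[
\|h_T(t)-\Phi(t)\|_2\le\sum_{j\ge j_0}\int_t^\infty\|(V_j-V_j^*)\Phi\|_2\,dt' .
\]
By Theorem \ref{beam}(4), the right side is finite and tends to $0$ as $t\to\infty$. Hence $h_T$ converges in $L^2$ to a solution $h$ with $h-\Phi\to0$. Differentiating the equation and using \eqref{Phi},
\[
\|\nabla^ah_T(t)\|_2\lesssim T^{-a/2}+\sum_{a'<a}\int_t^T\|\nabla^{a-a'}V\|_\infty\|\nabla^{a'}h_T\|_2\,dt' .
\]
The derivative bounds follow from \eqref{VQ} by induction on $a$, and they pass to the limit. The same inequality shows that $\|\nabla h\|_{\cH^4}\lesssim\int_0^\infty\|\nabla V\|_{\cW^4}\,dt$. This tends to $0$ as $j_0\to\infty$, by dominated convergence. \qed

Let $g(t)=e^{it\partial_y^2}g$ and define
\[
f_1=h\,g(t),\qquad f_2=\tfrac12Q\,\bar h\;\overline{\partial_y^{-2}g(t)},\qquad f=f_1+f_2,\qquad \tilde u=w+f+u_* .
\]
Here $u_*$ is the solution of Lemma \ref{decay}, and $\partial_y^{-2}g$ makes sense because $g$ has mean zero. The role of $f_2$ is to account for the term $Q\bar f_1$. Indeed $(i\partial_t+\partial_y^2)\overline{g(t)}=2\partial_y^2\overline{g(t)}$, so
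\begin{equation}\label{feq}
(i\partial_t+\Delta)f=Lf_1+\tfrac12\,\overline{\partial_y^{-2}g(t)}\,(i\partial_t+\Delta)(Q\bar h).
\end{equation}
By \eqref{VQ}, $\|f_2\|_{\cH^4}\lesssim\jt^{-1+}$. Lemma \ref{trapped}, \eqref{GN} and \eqref{exps} then give
\begin{equation}\label{f}
\|f\|_2\lesssim1,\qquad \|\nabla f\|_{\cH^1}\lesssim\jt^{-\frac12+},\qquad \|f\|_\infty\lesssim\jt^{-\beta-\frac14+},\qquad \|\nabla f\|_{\cW^1}\lesssim\jt^{-1+}.
\end{equation}
Together with \eqref{w} and Lemma \ref{decay}, this yields
\begin{equation}\label{utilde}
\|\tilde u\|_\infty\lesssim\jt^{-\beta+},\qquad \|\nabla\tilde u\|_{\cW^1}\lesssim\jt^{-2\beta+},\qquad \|\tilde u-w\|_\infty\lesssim\jt^{-\beta-\frac14+}.
\end{equation}

\begin{lemma}[Error estimate]\label{residual}
The error $\cR=(i\partial_t+\Delta)\tilde u-F(\tilde u)$ satisfies
\[
\|\cR(t)\|_2\lesssim\jt^{-\frac54+},\qquad \|\nabla\cR(t)\|_{\cH^1}\lesssim\jt^{-\frac54-\beta+}.
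\]
As $j_0\to\infty$, $\|\cR(t)\|_{\cH^2}\to0$ uniformly in $t$.
\end{lemma}

\emph{Proof:} By \eqref{feq},
\[
\cR=e+\tfrac12\,\overline{\partial_y^{-2}g(t)}\,(i\partial_t+\Delta)(Q\bar h)-Lf_2-(F'(w)-L)f-\cN-\cN_*,
\]
where
\[
\cN=F(w+f)-F(w)-F'(w)f,\qquad \cN_*=F(w+f+u_*)-F(w+f)-F(u_*).
\]
The first four terms are $O(\jt^{-2+})$ in $\cH^2$, which is enough since $\frac54+\beta<2$. This follows from Lemmas \ref{sum} and \ref{trapped}, from \eqref{f}, and from
\[
(i\partial_t+\Delta)(Q\bar h)=\bar h\,(i\partial_t+\Delta)Q+2\nabla Q\cdot\nabla\bar h+Q(2\Delta\bar h-V\bar h).
\]

Each monomial of $\cN$ has at least two factors $f$ or $\bar f$. Put one of them in $L^2$ and all other factors in $L^\infty$. This gives $\jt^{-2k\beta-\frac14+}=\jt^{-\frac54+}$. Now apply one or two derivatives. If a factor $f$ or $\bar f$ is differentiated, we put that factor in $L^2$ and gain $\jt^{-1/2}\le\jt^{-\beta}$. Otherwise a factor $w$ or $\bar w$ is differentiated, and we gain $\jt^{-\beta}$ by \eqref{w}.

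One part of $\cN_*$ is $F'(w)u_*$. By Lemmas \ref{sum} and \ref{decay}, its $\cH^2$ norm is
\[
\lesssim\jt^{\beta-\frac34+}\jt^{-2\beta-\frac12}=\jt^{-\frac54-\beta+}.
\]
Every other monomial of $\cN_*$ contains, up to conjugation, a factor $u_*$ and a further factor $u_*$ or $f$. Put the latter in $\cH^2$ and the rest in $\cW^2$. This gives $\jt^{-2\beta-\frac12-(2k-1)\beta+}=\jt^{-\frac32-\beta+}$.

As $j_0\to\infty$, both $w$ and $f$ tend to $0$ in $\cW^2$, while $f$ and $u_*$ stay bounded in $\cH^2$. So $\cN$ and $\cN_*$ tend to $0$ in $\cH^2$. The first four terms do so by Lemma \ref{sum}. \qed

\section{Proof of the main theorems}

We look for $u=\tilde u+\rho$, where
\begin{equation}\label{rho}
(i\partial_t+\Delta)\rho=F(\tilde u+\rho)-F(\tilde u)-\cR .
\end{equation}
This equation is locally well-posed in $\cH^a$ for $\frac32<a\le2$, since $\cH^a$ is an algebra on which $\cW^2$ acts by multiplication.

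\begin{theorem}\label{correction}
If $j_0$ is large, then \eqref{rho} has a solution $\rho\in C([0,\infty);\cH^{7/4})$ with $\|\rho(t)\|_{\cH^{7/4}}\to0$ as $t\to\infty$. Moreover $\|\rho(0)\|_{\cH^{7/4}}\to0$ as $j_0\to\infty$.
\end{theorem}

\emph{Proof:} Let $t_1$ be a large time, to be chosen independently of $j_0$. For $T>t_1$ let $\rho=\rho_T$ be the solution with $\rho(T)=0$. We claim that it exists on $[t_1,T]$ and satisfies
\begin{equation}\label{boot}
\|\rho(t)\|_2\le t^{-\frac15},\qquad \|\nabla\rho(t)\|_{\cH^1}\le t^{-\beta-\frac16}.
\end{equation}
Assume \eqref{boot} on a subinterval ending at $T$. By \eqref{GN}, $\|\rho\|_\infty\lesssim t^{-\beta-\frac16+}$. For any function $\rho'$ obeying this last bound, \eqref{utilde} and Lemma \ref{sum} show that
\begin{equation}\label{coef}
\text{the coefficients of }F'(\tilde u+\rho')-L\text{ are }O(t^{-\frac76+})\text{ in }\|\cdot\|_\infty .
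\end{equation}
With Lemma \ref{residual} we get $\|(i\partial_t+\Delta-L)\rho\|_2\lesssim t^{-\frac76-\frac15+}+t^{-\frac54+}$. Theorem \ref{linear} gives
\begin{equation}\label{imp1}
\|\rho(t)\|_2\lesssim t^{-\frac14+}.
\end{equation}
Next let $|\alpha|\in\{1,2\}$ and apply $\partial_x^\alpha$ to \eqref{rho}. Every monomial of $F(\tilde u+\rho)-F(\tilde u)$ contains $\rho$ or $\bar\rho$. So, ignoring conjugations, $(i\partial_t+\Delta-L)\partial_x^\alpha\rho$ is a sum of terms of four kinds, with the following bounds in $\|\cdot\|_2$.
\begin{enumerate}
\item The term $(F'(\tilde u+\rho)-L)\partial_x^\alpha\rho$ is $O(t^{-\frac43-\beta+})$, by \eqref{coef}.
\item The terms in which a derivative falls on $\tilde u$ are $\lesssim t^{-1-\beta+}\|\rho\|_{\cH^1}\lesssim t^{-\frac65-\beta+}$, by \eqref{utilde}.
\item The terms in which two different factors $\rho$ are differentiated are $\lesssim t^{-1+\beta+}\|\nabla\rho\|_4^2\lesssim t^{-\frac43-\beta+}$, by \eqref{GN}.
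\item The term $\partial_x^\alpha\cR$ is $O(t^{-\frac54-\beta+})$.
\end{enumerate}
Theorem \ref{linear} now gives
\begin{equation}\label{imp2}
\|\nabla\rho(t)\|_{\cH^1}\lesssim t^{-\beta-\frac15+}.
\end{equation}
Since $\kappa$ is small and $t_1$ is large, \eqref{imp1} and \eqref{imp2} improve \eqref{boot} by a factor $2$. The claim follows by continuity.

For $T'>T$, \eqref{coef} and Theorem \ref{linear} give
\[
\sup_{[t_1,T]}\|\rho_T-\rho_{T'}\|_2\lesssim T^{-\frac15+}+t_1^{-\frac16+}\sup_{[t_1,T]}\|\rho_T-\rho_{T'}\|_2 ,
\]
and the last term is absorbed. By interpolation with \eqref{boot}, $\rho_T$ converges in $\cH^{7/4}$, locally uniformly in time, to a solution $\rho$ on $[t_1,\infty)$ which satisfies \eqref{boot}. The same absorption argument shows that
\[
\sup_{t\ge t_1}\|\rho(t)\|_2\lesssim\int_{t_1}^\infty t^\kappa\|\cR(t)\|_2\,dt .
\]
By Lemma \ref{residual} and dominated convergence, this tends to $0$ as $j_0\to\infty$. Hence $\rho(t_1)\to0$ in $\cH^{7/4}$. On the fixed interval $[0,t_1]$, $\tilde u$ is bounded in $\cW^2$ and $\cR\to0$ in $\cH^2$. By Gronwall's inequality in $\cH^{7/4}$, for $j_0$ large $\rho$ extends to $[0,t_1]$, and it tends to $0$ there as $j_0\to\infty$. \qed

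\textbf{Proof of Theorem \ref{main2}:} The function
\[
u=u_*+w+h\,g(t)+f_2+\rho
\]
solves the equation on $[0,\infty)$ and is continuous with values in $\cE\cap L^\infty$. All terms but $w$ are continuous in $L^2$, and $\partial_tw=i(\Delta w-F(w)-e)$ is bounded in $L^2$. So $u$ is a solution in the sense of Section 1.

Let $j_0\to\infty$. The terms $w(0)$, $f_2(0)$ and $\rho(0)$ tend to $0$ in $\cE$ and in $\dot H^\sigma_xH^1_y$. We also have $\|h(0)\|_{L^2(\R^m)}=1$ and $\nabla h(0)\to0$ in $H^1$. Therefore
\[
\|h(0)g\|_{\cE}\to\|g'\|_{L^2(\T)},\qquad \|h(0)g\|_{\dot H^\sigma_xH^1_y}\to0 .
\]
We fix $j_0$ so large that \eqref{close} holds.

Now let $t\to\infty$. The terms $(h-\Phi)g(t)$, $f_2$ and $\rho$ tend to $0$ in $H^1(\R^m\times\T)$. The solution $u_*$ scatters in $H^1$ by Theorem \ref{zhao}. By Theorem \ref{beam}(1) and the summable bound \eqref{wenergy}, $e^{-it\Delta}w(t)$ converges in $\dot H^1$. This proves \eqref{asym}, with $u^+=\lim e^{-it\Delta}(u_*(t)+w(t))$.

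Finally, suppose that $u$ scatters. The $y$-component of \eqref{asym} then shows that $(e^{-it\Delta}\Phi(t))\,g'$ converges in $L^2(\R^m\times\T)$. By \eqref{Phi} its $x$-gradient tends to $0$. So the limit is an $L^2$ function independent of $x$, and it must vanish. But the norm of $(e^{-it\Delta}\Phi(t))\,g'$ equals $\|g'\|_{L^2(\T)}$ for all $t$. Hence $g'=0$, and $g=0$ because it has mean zero. \qed

\textbf{Proof of Theorem \ref{main1}:} Schwartz functions are dense in $\cE$. Indeed, for $u\in\cE$, H\"older's inequality gives
\[
\|u\,\nabla(\eta(x/R))\|_{L^2}\lesssim R^{\frac{mk}{2k+2}-1}\|u\|_{L^{2k+2}},
\]
and $\frac{mk}{2k+2}<1$. So $\eta(x/R)u\to u$ in $\cE$, and it remains to mollify. Given a Schwartz function $\phi$ and $\epsilon>0$, apply Theorem \ref{main2} with a mean zero $g$ such that $0<\|g'\|_{L^2}\le\epsilon$. The resulting solution does not scatter, and its datum is within $2\epsilon$ of $\phi$ in $\cE$. \qed

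\end{document}
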